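\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ext}{{\textstyle\bigwedge}^2}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}

\title[Euler Classes and Quasi-K\"ahler Groups]{Euler Classes of Type $(1,1)$ and Quasi-K\"ahler Groups that are not Quasi-Projective}
\author{Claude}
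\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fundamental group of a Zariski open subset of a compact K\"ahler manifold need not be that of a smooth quasi-projective variety. More precisely, we attach a two-step nilpotent group to each number field $L$, and prove that it is quasi-K\"ahler exactly when $L$ is totally imaginary, and quasi-projective exactly when $L$ contains a CM field. If $L$ contains no CM field, not even the profinite completion comes from a normal variety. We also show that among $(\C^*)^k$-bundles over complex tori the phenomenon first occurs over a torus of dimension four. Finally, we give a counterexample of dimension seven whose group has a quasi-projective subgroup of index two.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Kodaira every compact K\"ahler surface deforms to a projective one. Voisin \cite{Voi04,Voi06} showed that from dimension four on, a compact K\"ahler manifold need not even have the homotopy type of a projective manifold. For fundamental groups the results point the other way. The fundamental group of a compact K\"ahler manifold is that of a projective manifold if the group is linear, by work of Campana, Claudon and Eyssidieux \cite{CCE14,Cla18}, or if the manifold is a threefold, by Claudon, H\"oring and Lin \cite{CHL19}. See also the recent preprint of Jiang and Li \cite{JiLi26}. In particular, all nilpotent K\"ahler groups are projective.

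This paper concerns open manifolds. A {\bf quasi-K\"ahler manifold} is the complement of a normal crossing divisor in a connected compact K\"ahler manifold, and its fundamental group is called a {\bf quasi-K\"ahler group}. A {\bf quasi-projective group} is the fundamental group of a smooth quasi-projective variety. Throughout, varieties are complex and irreducible, and dimensions of complex manifolds are complex dimensions. The two classes of groups are usually studied side by side, by means of mixed Hodge theory \cite{Mor78,Ara97,ArNo99}. The following question is recorded as an open problem in Suciu's survey \cite{Suc11}, and to our knowledge it has not been answered since.

\begin{question}\label{quest}
Is every quasi-K\"ahler group quasi-projective?
\end{question}

We show that the answer is no. Our starting point comes from Sasaki geometry. Boyer, Huang and T{\o}nnesen-Friedman \cite{BHT21}, building on Nozawa \cite{Noz14}, vary the transverse complex structure of a Sasaki manifold and use the $(0,2)$ part of the Euler class as the obstruction to remaining Sasakian. There the Euler class is a polarization, so keeping it of type $(1,1)$ keeps the transverse geometry algebraic. We apply the same obstruction to several Euler classes, none of them positive, and find that keeping them all of type $(1,1)$ can \emph{prevent} the transverse geometry from being algebraic. Over a torus the Euler classes are the commutator relations of the total space, so the constraint is recorded in the fundamental group.

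For a commutative ring $R$ put
$$N(R)=\left\{\begin{pmatrix}1&x&z&z'\\0&1&y&y'\\0&0&1&0\\0&0&0&1\end{pmatrix}~\middle|~x,y,y',z,z'\in R\right\}.$$
Recall that a CM field is a totally imaginary quadratic extension of a totally real number field. Our first main result is

\begin{theorem}\label{fieldthm}
Let $L$ be a number field with ring of integers $\cO_L$. The group $N(\cO_L)$ is quasi-K\"ahler if and only if $L$ is totally imaginary. Moreover, the following are equivalent:
\begin{enumerate}
\item $N(\cO_L)$ is quasi-projective;
\item some subgroup of finite index in $N(\cO_L)$ has the same profinite completion as the fundamental group of a normal variety;
\item $L$ contains a CM field.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{quarticcor}
For $L=\Q[t]/(t^4+t+1)$ the group $N(\cO_L)$ is quasi-K\"ahler, and it is not commensurable with the fundamental group of any normal variety. It is a cocompact lattice in $N(\C)\times N(\C)$, and this Lie group also contains quasi-projective cocompact lattices.
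\end{corollary}

So the difference between the two classes is invisible to the real Malcev Lie algebra. The groups above are realized by $(\C^*)^k$-bundles over complex tori, and our second main result finds the smallest tori that give counterexamples.

\begin{theorem}\label{torusthm}
Every holomorphic principal $(\C^*)^k$-bundle over a complex torus of dimension at most $3$ is diffeomorphic to a smooth quasi-projective variety. On the other hand, there is a holomorphic principal $(\C^*)^4$-bundle $M$ over a complex torus of dimension $4$ such that no subgroup of finite index in $\pi_1(M)$ has the same profinite completion as the fundamental group of a normal variety.
\end{theorem}

By leaving the class of nilpotent groups we can lower the dimension of the total space, and obtain an obstruction that disappears on a double cover.

\begin{theorem}\label{seventhm}
There is an aspherical quasi-K\"ahler manifold of dimension $7$ whose fundamental group is not quasi-projective, but has a quasi-projective subgroup of index two.
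\end{theorem}

Taking products with $\C^{n-7}$ gives

\begin{corollary}
In every dimension $n\geq 7$ there is an aspherical quasi-K\"ahler manifold whose fundamental group is not quasi-projective.
\end{corollary}

We do not know whether $7$ is the least possible dimension.

\begin{remark}
The idea of excluding algebraicity by forcing a number field to act on a Hodge structure of weight one is Voisin's \cite{Voi04}. Two of the four Euler classes in Theorem \ref{torusthm} are modelled on the Poincar\'e bundle and its twist in \cite{Voi06}. Her arguments use cohomology classes that the fundamental group does not see. In the open case there is the further difficulty that $H^1$ may have weight two, where polarizability is no restriction. We deal with this in Lemma \ref{cdflem}. That $\C^*$-bundles over tori have nilpotent quasi-K\"ahler groups is well known, cf. Section 6 of \cite{AgCa23}.
\end{remark}

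\section{Torus Bundles and Their Fundamental Groups}

If $H$ is a vector space and $u\in\ext H$, the {\bf support} of $u$ is the smallest subspace $U$ with $u\in\ext U$, and the {\bf rank} of $u$ is $\dim U$. The elements of rank two are the nonzero products $x\wedge y$. Ranks add for elements whose supports are independent.

If $H$ is a rational vector space, the group $\Aut(\C)$ of all field automorphisms acts on $H_\C=H\otimes\C$ through the second factor. We write $c\in\Aut(\C)$ for complex conjugation. A {\bf conjugate of $c$} is an element $\tau c\tau^{-1}$ with $\tau\in\Aut(\C)$.

\subsection{Euler Classes of Type $(1,1)$}
Let $B$ be a closed connected manifold, and let $e=(e_1,\dots,e_k)$ be classes in $H^2(B,\Z)$. We denote by $M(B,e)$ the smooth principal $(\C^*)^k$-bundle with these Euler classes.

\begin{lemma}\label{bundlelem}
Suppose that $B$ has a K\"ahler complex structure for which every $e_j$ is of type $(1,1)$. Then $M(B,e)$ is a holomorphic principal bundle whose total space is quasi-K\"ahler. If $B$ is projective, the total space is quasi-projective.
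\end{lemma}

\begin{proof}
By the Lefschetz theorem on $(1,1)$-classes there are holomorphic line bundles $\cL_j$ with $c_1(\cL_j)=e_j$. The fiber product over $B$ of the bundles $\mathbb P(\cO\oplus\cL_j)$ is an iterated projective bundle. So it is compact K\"ahler, and projective if $B$ is. The zero and infinity sections define a normal crossing divisor in it with complement $M(B,e)$.
\end{proof}

The manifold $M(B,e)$ does not depend on a complex structure. We may therefore change the complex structure of $B$ freely, as long as the components $e_j^{0,2}$ remain zero.

Now let $B=T=\Lambda_\R/\Lambda$ be a torus. The $e_j$ are then integral alternating forms on $\Lambda$, and $e_j$ is of type $(1,1)$ for a complex structure $J$ on $\Lambda_\R$ if and only if it is $J$-invariant. Central extensions of $\Lambda$ by $\Z^k$ are classified by their commutator forms in $H^2(\Lambda,\Z^k)=\Hom(\ext\Lambda,\Z^k)$, and $\pi_1(M(T,e))$ is isomorphic to the extension
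$$0\longrightarrow\Z^k\longrightarrow\Gamma(\Lambda,e)\longrightarrow\Lambda\longrightarrow0$$
with commutator form $e$. When $k=1$ and $e_1$ is a polarization, the associated circle bundle is one of the Sasaki nilmanifolds of \cite{Noz14,BHT21}.

\subsection{Recovering the Euler Classes from the Group}
For a finitely generated group $\pi$ we put
$$H(\pi)=H^1(\pi,\Q),\qquad K(\pi)=\ker\bigl(\cup:\ext H(\pi)\to H^2(\pi,\Q)\bigr).$$
If $Y$ is a connected CW complex with fundamental group $\pi$, then $H^1(Y,\Q)=H(\pi)$ and $H^2(\pi,\Q)$ injects into $H^2(Y,\Q)$. Hence $K(\pi)$ is also the kernel of the cup product of $Y$.

Let $\gr_n\pi=\gamma_n\pi/\gamma_{n+1}\pi$ be the quotients of the lower central series, with $\gamma_1\pi=\pi$. By a result of Sullivan \cite{Sul75,Lam86}, $K(\pi)$ is the image of the transpose of the commutator map
\begin{equation}\label{bracket}
\ext(\gr_1\pi\otimes\Q)\longrightarrow\gr_2\pi\otimes\Q.
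\end{equation}

\begin{lemma}\label{eulerlem}
Suppose that $e_1,\dots,e_k$ are linearly independent, and let $\pi$ have finite index in $\Gamma(\Lambda,e)$. Then $\gr_3\pi=0$, $H(\pi)=\Hom(\Lambda,\Q)$, and $K(\pi)$ is the span of the $e_j$.
\end{lemma}

\begin{proof}
The image of $\pi$ in $\Lambda$ has finite index. By independence, $\gamma_2\pi$ has finite index in the central subgroup $\Z^k$. So $\gamma_3\pi$ is trivial, and the map \eqref{bracket} is $e\otimes\Q$.
\end{proof}

\subsection{Rigid Configurations}
Write $H=H(\pi)$ and $K=K(\pi)$, and let $\Aut(H_\C,K_\C)$ be the group of linear automorphisms of $H_\C$ that map $K_\C$ onto itself.

\begin{definition}
A {\bf rigid configuration} for $\pi$ is a nonempty finite set $\Sigma$ of lines in $H_\C$ such that
\begin{enumerate}
\item $\Sigma$ is preserved by $\Aut(H_\C,K_\C)$ and by $\Aut(\C)$;
\item for each $\C x\in\Sigma$ there is a $y\in H_\C$ with $0\neq x\wedge y\in K_\C$.
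\end{enumerate}
We let $\cE(\Sigma)$ be the space of functions $\eps:\Sigma\to\Q$ such that $\eps(\ell)=-\eps(\ell')$ whenever $\ell\neq\ell'$ and $\ell\wedge\ell'\subset K_\C$.
\end{definition}

A point of projective space with finite $\Aut(\C)$-orbit has algebraic coordinates. So $\Aut(\C)$ acts on $\Sigma$, and hence on $\cE(\Sigma)$, through the Galois group of a finite Galois extension of $\Q$. The next lemma says that this representation is a profinite invariant.

\begin{lemma}\label{profinitelem}
Let $\pi$ and $\pi'$ be finitely generated groups with isomorphic profinite completions. If $\gr_3\pi$ is finite, so is $\gr_3\pi'$. If $\Sigma$ is a rigid configuration for $\pi$, there is a rigid configuration $\Sigma'$ for $\pi'$ such that $\cE(\Sigma')\cong\cE(\Sigma)$ as representations of $\Aut(\C)$.
\end{lemma}

\begin{proof}
Profinite completion is exact on finitely generated nilpotent groups. Thus the quotients of the closed lower central series of $\hat\pi$ are the groups $\gr_n\pi\otimes\hat\Z$, compatibly with commutators. This gives the first claim. By \eqref{bracket} it also gives, for each prime $p$, an isomorphism of pairs $(H',K')\otimes\Q_p\cong(H,K)\otimes\Q_p$, where $H'=H(\pi')$ and $K'=K(\pi')$.

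For each $p$ choose a field isomorphism $\overline{\Q}_p\cong\C$, so that $G_p=\Gal(\overline{\Q}_p/\Q_p)$ becomes a subgroup of $\Aut(\C)$. Extending scalars, we obtain a linear isomorphism $\phi_p:(H'_\C,K'_\C)\to(H_\C,K_\C)$ that commutes with $G_p$. Put $\Sigma'=\phi_p^{-1}\Sigma$. The maps $\phi_q\phi_p^{-1}$, for $q$ prime, and $\phi_p\tau\phi_p^{-1}\tau^{-1}$, for $\tau\in\Aut(\C)$, belong to $\Aut(H_\C,K_\C)$. Hence $\Sigma'$ is independent of $p$ and is preserved by $\Aut(\C)$. The other conditions on a rigid configuration are transported by $\phi_p$.

The representations $\cE(\Sigma)$ and $\cE(\Sigma')$ factor through a common finite Galois group, in which the image of $G_p$ is a decomposition group at $p$. The map $\phi_p$ shows that their characters agree on this subgroup. By Chebotarev's theorem every element is conjugate into such a subgroup, so the characters are equal.
\end{proof}

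\section{Hodge Theory of the Euler Classes}

In this section $Y$ is either a quasi-K\"ahler manifold with a fixed compactification, or a normal variety. In the first case let $\nu:\tilde Y\to Y$ be the identity. In the second case use Chow's lemma and resolution of singularities to choose a proper birational morphism $\nu:\tilde Y\to Y$, where $\tilde Y$ is the complement of a normal crossing divisor in a projective manifold. The fibers of $\nu$ are connected by Zariski's main theorem, so $\pi_1(\tilde Y)\to\pi_1(Y)$ is onto. We put $\pi=\pi_1(Y)$, $H=H(\pi)$ and $K=K(\pi)$.

We need the following part of Deligne's theory.

\begin{theorem}[\cite{Del71,Del74}]\label{delignethm}
There is a decomposition
$$H_\C=H^{1,0}\oplus H^{0,1}\oplus H^{1,1},\qquad\overline{H^{p,q}}=H^{q,p},$$
with the following properties.
\begin{enumerate}
\item $K_\C$ is a bigraded subspace of $\ext H_\C$.
\item If $x\in H^{1,0}\oplus H^{1,1}$, then $\nu^*x$ is represented by a closed holomorphic $1$-form on $\tilde Y$ with logarithmic poles at infinity. A holomorphic $2$-form with logarithmic poles at infinity that is exact on $\tilde Y$ vanishes.
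\item $H^{1,0}\oplus H^{0,1}$ is the complexification of a rational Hodge structure of weight one. If $Y$ is a variety, this Hodge structure has a rational polarization, and the bigrading of $H_\C$ is preserved by the automorphisms of $Y$.
\end{enumerate}
\end{theorem}

Indeed, $H^1(\tilde Y,\Q)$ has a mixed Hodge structure with these three Hodge types, in which $W_1$ is the first cohomology of the compactification and $F^1$ is the space of logarithmic $1$-forms. Logarithmic forms are closed and inject into cohomology. This is Section 3.2 of \cite{Del71}, and apart from rational polarizability it needs only a K\"ahler compactification, cf. Section 8.4 of \cite{Voi02}. The injection $\nu^*:H\to H^1(\tilde Y,\Q)$ and the cup product of $Y$ are morphisms of mixed Hodge structures; for singular $Y$ see Section 8.2 of \cite{Del74}. The decomposition is Deligne's bigrading, which is functorial and compatible with tensor products. Here it is given by $H^{1,0}=F^1\cap W_1$ and $H^{1,1}=F^1\cap\overline{F^1}$.

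We let $(s,t)\in\bS=(\C^*)^2$ act on $H^{p,q}$ by $s^pt^q$. Item (1) says that the connected group $\bS$ acts through $\Aut(H_\C,K_\C)$. Its eigenvectors are said to be of {\bf pure type}.

\subsection{Euler Classes of Rank Two}
The next lemma shows that certain Euler classes are forced to be of type $(1,1)$ on \emph{every} $Y$ with the given fundamental group. It is a variant of the logarithmic Castelnuovo--de Franchis theorem \cite{Ara97,Bau97}, and is related to Morgan's restrictions on the types of relations \cite{Mor78}. We give a direct proof that covers singular $Y$.

\begin{lemma}\label{cdflem}
Suppose that $\gr_3\pi$ is finite. If $x,y\in H_\C$ are of pure type and $0\neq x\wedge y\in K_\C$, then one of them has type $(1,0)$ and the other has type $(0,1)$.
\end{lemma}

\begin{proof}
Otherwise both lie in $H^{1,0}\oplus H^{1,1}$, or both lie in $H^{0,1}\oplus H^{1,1}$. After conjugating we may assume the former. Let $\xi,\eta$ be logarithmic $1$-forms representing $\nu^*x,\nu^*y$. The form $\xi\wedge\eta$ is logarithmic and exact, so it is zero. Let $E_{ij}$ be the elementary $4\times4$ matrices and put
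$$\Omega=\xi\,(E_{12}+E_{23})+\eta\,E_{34}.$$
Then $d\Omega=0$ and $\Omega\wedge\Omega=0$, so the equation $du=u\Omega$ is integrable. Its monodromy is a homomorphism $\rho$ from $\pi_1(\tilde Y)$ to the upper unitriangular matrices, and the superdiagonal of $\rho(g)$ is $(x(g),x(g),y(g))$.

We claim that $\rho$ factors through $\pi$. Let $Z$ be the fiber of $\nu$ over a point of $Y$. On the preimage of a contractible neighborhood of that point, $\xi$ and $\eta$ are differentials of holomorphic functions. These functions are constant on the compact connected analytic set $Z$. So $\Omega$ pulls back to zero on the regular part of $Z$, and every local solution $u$ is locally constant on $Z$. The germs of solutions whose value is the identity matrix therefore form a section over $Z$ of the sheaf of solutions. This section extends to a neighborhood of $Z$, which by properness contains the preimage of a neighborhood in $Y$. Thus the local system of solutions is trivial on the preimages of small open sets of $Y$. Since preimages of connected open sets are connected, it descends to $Y$. This proves the claim.

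Choose $g\in\pi$ with $x(g)\neq0$. As $x$ and $y$ are independent, there is an $h\in\pi$ with $\delta=x(g)y(h)-x(h)y(g)\neq0$. From $[E_{12}+E_{23},E_{34}]=E_{24}$, $[E_{12}+E_{23},E_{24}]=E_{14}$ and $[E_{34},E_{24}]=0$ we get
$$\rho([g,[g,h]])=1+x(g)\,\delta\,E_{14},$$
which has infinite order. But $\rho$ is trivial on $\gamma_4\pi$, and $\gr_3\pi$ is finite. This is a contradiction.
\end{proof}

\subsection{An Obstruction to Quasi-Projectivity}
Algebraicity enters only through the following observation.

\begin{lemma}\label{pollem}
Let $U$ be a rational Hodge structure of weight one with a rational polarization. Let $\Sigma$ be a set of lines of pure type in $U_\C$ that is preserved by $\Aut(\C)$. Then for every $\ell\in\Sigma$ and every conjugate $c'$ of $c$, the lines $\ell$ and $c'\ell$ have opposite types.
\end{lemma}

\begin{proof}
Let $\psi$ be the polarization, extended bilinearly to $U_\C$. It vanishes on two vectors of the same type, and $\psi(v,cv)\neq0$ for every nonzero $v$ of pure type. Write $c'=\tau c\tau^{-1}$ and $\ell=\C x$. The vector $v=\tau^{-1}x$ spans a line of $\Sigma$, so it is of pure type. Since $\psi$ is rational, $\psi(x,c'x)=\tau(\psi(v,cv))\neq0$.
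\end{proof}

\begin{theorem}\label{obsthm}
Let $\Gamma$ be a finitely generated group with $\gr_3\Gamma$ finite, and let $\Sigma$ be a rigid configuration for $\Gamma$.
\begin{enumerate}
\item If $\Gamma$ is quasi-K\"ahler, then $c$ fixes no line of $\Sigma$.
\item If $\Gamma$ has the same profinite completion as the fundamental group of a normal variety, then there is a nonzero $\eps\in\cE(\Sigma)$ such that
\begin{equation}\label{signeqn}
\eps\circ c'=-\eps\quad\text{for every conjugate $c'$ of $c$.}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The conclusion of (2) depends only on the isomorphism class of the representation $\cE(\Sigma)$. So by Lemma \ref{profinitelem} we may assume in both cases that $\Gamma=\pi_1(Y)$.

The connected group $\bS$ preserves the finite set $\Sigma$, so each line $\C x\in\Sigma$ is of pure type. The subspace $\{y~|~x\wedge y\in K_\C\}$ is then $\bS$-invariant and strictly contains $\C x$. Hence it contains a vector of pure type independent of $x$. By Lemma \ref{cdflem}, $x$ has type $(1,0)$ or $(0,1)$, which proves (1).

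Let $\eps$ be $1$ on the lines of type $(1,0)$ and $-1$ on those of type $(0,1)$. Lemma \ref{cdflem} shows that $\eps\in\cE(\Sigma)$. If $Y$ is a variety, then \eqref{signeqn} follows from Theorem \ref{delignethm}(3) and Lemma \ref{pollem}.
\end{proof}

\subsection{Proof of Theorem \ref{fieldthm} and Corollary \ref{quarticcor}}
The entries $(x,y,y')$ exhibit $N(\cO_L)$ as a central extension of $\Lambda=\cO_L^3$ by $\cO_L^2$, with commutator form
$$e\bigl((x_1,y_1,y'_1),(x_2,y_2,y'_2)\bigr)=(x_1y_2-x_2y_1,\ x_1y'_2-x_2y'_1).$$
After choosing a $\Z$-basis of $\cO_L^2$ we have $N(\cO_L)=\Gamma(\Lambda,e)$. Composing the three coordinates with the embeddings $\sigma:L\to\C$ gives a basis $x_\sigma,y_\sigma,y'_\sigma$ of $\Hom(\Lambda,\C)$. The $2[L:\Q]$ components of $e$ have the same complex span as the forms $x_\sigma\wedge y_\sigma$ and $x_\sigma\wedge y'_\sigma$, so they are independent. By Lemma \ref{eulerlem}, every subgroup of finite index in $N(\cO_L)$ has
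$$K_\C=\bigoplus_\sigma K_\sigma,\qquad K_\sigma=x_\sigma\wedge(\C y_\sigma\oplus\C y'_\sigma).$$

The rank of an element of $K_\C$ is twice the number of its nonzero components. So the elements of rank at most two form the union of the planes $K_\sigma$, and $\Aut(H_\C,K_\C)$ permutes these planes. The line $\C x_\sigma$ is the intersection of the supports of the nonzero elements of $K_\sigma$. Also $\tau x_\sigma=x_{\tau\sigma}$ for $\tau\in\Aut(\C)$. Hence $\Sigma=\{\C x_\sigma\}$ is a rigid configuration, which we identify with the set of embeddings of $L$.

If $N(\cO_L)$ is quasi-K\"ahler, then $L$ has no real embedding by Theorem \ref{obsthm}(1). Conversely, let $L$ be totally imaginary, and let $\Phi$ contain one embedding from each conjugate pair. Give $T=\Lambda_\R/\Lambda$ the complex structure whose $(1,0)$-forms are spanned by
$$x_\sigma\quad(\sigma\in\Phi),\qquad y_\sigma,\ y'_\sigma\quad(\sigma\notin\Phi).$$
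Then all of $K_\C$ is of type $(1,1)$, and $N(\cO_L)$ is quasi-K\"ahler by Lemma \ref{bundlelem}. This proves the first statement.

Suppose that $L$ contains a CM field $E$. Choose a CM type $\Phi_E$ of $E$, and let $\Phi$ consist of the embeddings of $L$ that restrict to elements of $\Phi_E$. Then $T$ is isogenous to a product of copies of the tori $\C^{\Phi_E}/\cO_E$ and $\C^{\bar\Phi_E}/\cO_E$. These are Abelian varieties, cf. Section 22 of \cite{Mum70}. So (3) implies (1) by Lemma \ref{bundlelem}. Clearly (1) implies (2).

Assume (2), and let $\eps$ be given by Theorem \ref{obsthm}(2). Let $\Delta\subset\Aut(\C)$ be generated by the products of two conjugates of $c$. This subgroup is normal, it fixes $\eps$, and $c$ is central modulo $\Delta$. By Galois theory the quotient $\Sigma/\Delta$ is the set of embeddings of a subfield $E\subset L$. On this set $c$ commutes with $\Aut(\C)$, and it acts nontrivially because $\eps\circ c=-\eps\neq\eps$. So there is a nontrivial automorphism $\kappa$ of $E$ with $\sigma\kappa=c\sigma$ for every embedding $\sigma$ of $E$. This means that $E$ is a CM field, and Theorem \ref{fieldthm} is proved.

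For Corollary \ref{quarticcor}, note that $t^4+t+1$ has no real root. It is irreducible modulo $2$ and has an irreducible cubic factor modulo $3$, so its Galois group is $S_4$. Therefore the only subfields of $L$ are $\Q$ and $L$. Neither is a CM field, since neither has a subfield of index two. Connected finite covers of normal varieties are normal varieties, so the first statement follows from Theorem \ref{fieldthm}. Finally, $N(\cO_F)$ is a cocompact lattice in $N(F\otimes\R)=N(\C)\times N(\C)$ for every totally imaginary quartic field $F$, and it is quasi-projective for $F=\Q(e^{2\pi i/5})$. \qed

\section{Bundles over Tori of Small Dimension}

\subsection{Tori of Dimension at Most Three}
The first half of Theorem \ref{torusthm} follows from Lemma \ref{bundlelem} and

\begin{lemma}
Let $T=\Lambda_\R/\Lambda$ be a complex torus of dimension at most $3$, and let $e_1,\dots,e_k$ be integral classes of type $(1,1)$. Then $\Lambda_\R$ has a complex structure for which $T$ is an Abelian variety and all the $e_j$ are of type $(1,1)$.
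\end{lemma}

\begin{proof}
Put $V=\Lambda\otimes\Q$, let $J$ be the given complex structure, and let $G\subset GL(V)$ be the algebraic group over $\Q$ that fixes every $e_j$. The circle $\exp(\R J)$ lies in $G(\R)$. Conjugating $J$ by $G(\R)$ keeps the $e_j$ of type $(1,1)$.

We first move $J$ to a special position, as in Mumford's construction of CM points \cite{Mum69}. By Mostow's theorem \cite{Mos56}, the identity component of $G$ has a reductive Levi subgroup $R$ defined over $\Q$, and the circle is $G(\R)$-conjugate into $R(\R)$. So we may assume that $J$ lies in a Cartan subalgebra of the Lie algebra of $R(\R)$. The $R(\R)$-conjugates of the regular elements of this subalgebra form a nonempty open set, which contains a rational point. The centralizer of that point is a conjugate Cartan subalgebra defined over $\Q$. After conjugating $J$ again we therefore have $J\in\mathfrak s\otimes\R$, where $\mathfrak s$ is a rational space of commuting semisimple endomorphisms of $V$ that are skew for every $e_j$.

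Decompose $V$ into irreducible $\mathfrak s$-modules. The real span of each summand is $J$-invariant, so each has even dimension. If all have dimension two, the torus is isogenous to a product of elliptic curves and we are done. Otherwise $V=V_1\oplus V_2$, with $V_1$ irreducible of dimension $4$ or $6$, and $\dim V_2\leq2$. Each $e_j$ induces a map of modules $V_1\to V_2^*$, which must vanish. So $V_1$ and $V_2$ are orthogonal for every $e_j$.

We keep $J$ on $V_2\otimes\R$. It suffices to find a \emph{rational} endomorphism $J'$ of $V_1$ with $J'^2=-1$ that preserves the $e_j$, because the corresponding torus is isogenous to a power of $\C/\Z[i]$. If all the $e_j$ vanish on $V_1$, any rational $J'$ with $J'^2=-1$ will do. Otherwise one of them is nondegenerate on $V_1$, by irreducibility. The algebra generated by $\mathfrak s$ on $V_1$ is a field over which $V_1$ has dimension one. Adjunction for the nondegenerate form is an involution of this field, equal to $-1$ on $\mathfrak s$. It is nontrivial since $\mathfrak s$ acts nontrivially. So its fixed field $F$ satisfies $\dim_FV_1=2$.

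As $\mathfrak s$ is skew for every $e_j$, we have $e_j(au,v)=e_j(u,av)$ for all $a\in F$ and $u,v\in V_1$. Hence every $e_j$ factors through the second exterior power of $V_1$ over $F$, and is invariant under $SL_2(F)$. We take $J'=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in SL_2(F)$.
\end{proof}

\subsection{A Torus of Dimension Four}\label{foursect}
Let $L=\Q(\theta)$, where $\theta^4-2\theta^2+2=0$, and fix $\alpha\in\C$ with $\alpha^2=1+i$. The embeddings $\sigma_1,\dots,\sigma_4$ of $L$ send $\theta$ to
$$\theta_1=\alpha,\qquad\theta_2=-\alpha,\qquad\theta_3=\bar\alpha,\qquad\theta_4=-\bar\alpha.$$
Define $j^*$ by $\theta_{j^*}=-\theta_j$. The group $\Aut(\C)$ permutes the indices and commutes with $j\mapsto j^*$.

\begin{lemma}\label{quarticlem}
If $\eps:\{1,2,3,4\}\to\Q$ satisfies \eqref{signeqn} and $\eps(j^*)=-\eps(j)$ for all $j$, then $\eps=0$.
\end{lemma}

\begin{proof}
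None of $1+i$, $1-i$ and their product $2$ is a square in $\Q(i)$. So there is a $\tau\in\Aut(\C)$ with $\tau\alpha=\alpha$ and $\tau\bar\alpha=-\bar\alpha$. Now $c$ sends $\theta_1$ to $\theta_3$, while $\tau c\tau^{-1}$ sends $\theta_1$ to $\theta_4$. Hence $\eps(3)=-\eps(1)=\eps(4)=-\eps(3)$, and all four values vanish.
\end{proof}

Let $\Lambda=\Z[\theta]^2$ and $T=\Lambda_\R/\Lambda$. The forms $x_j(u,v)=\sigma_j(u)$ and $y_j(u,v)=\sigma_j(v)$ are a basis of $\Hom(\Lambda,\C)$. Let $U\subset\Hom(\Lambda,\Q)$ be the space of forms that depend only on $u$, so that the $x_j$ span $U_\C$. Put
\begin{align*}
e_1&=\sum_j\theta_j\,x_j\wedge x_{j^*},&e_2&=\sum_j\theta_j^3\,x_j\wedge x_{j^*},\\
e_3&=\sum_jx_j\wedge y_j,&e_4&=\sum_j\theta_j\,x_j\wedge y_j.
\end{align*}
The values of these forms on $\Lambda$ are algebraic integers fixed by $\Aut(\C)$, so the forms are integral. Since $\alpha^2\neq\bar\alpha^2$, the forms $e_1,e_2$ have the same complex span as $x_1\wedge x_2$ and $x_3\wedge x_4$. In particular the four forms are independent.

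Give $T$ the complex structure in which $x_1,x_4,y_2,y_3$ have type $(1,0)$. Their conjugates are $x_3,x_2,y_4,y_1$, so all four forms are of type $(1,1)$. By Lemma \ref{bundlelem}, $M=M(T,e)$ is a holomorphic $(\C^*)^4$-bundle and a quasi-K\"ahler manifold of dimension $8$.

\begin{proof}[Proof of the second half of Theorem \ref{torusthm}]
Let $\Gamma$ have finite index in $\pi_1(M)$. By Lemma \ref{eulerlem} the elements of $K_\C=K(\Gamma)\otimes\C$ are
$$\beta=\lambda\,x_1\wedge x_2+\mu\,x_3\wedge x_4+\sum_j(s+t\theta_j)\,x_j\wedge y_j,\qquad\lambda,\mu,s,t\in\C.$$
If $(s,t)\neq(0,0)$, at least three of the numbers $s+t\theta_j$ are nonzero, and the part of $\beta^3$ of degree three in the $y_j$ is nonzero. If $s=t=0$, then $\beta^3=0$. So $U_\C$ is the sum of the supports of the elements of $K_\C$ whose cube vanishes. It is therefore preserved by $\Aut(H_\C,K_\C)$.

It follows that this group preserves the image of $K_\C$ in
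$$(U_\C\wedge H_\C)/\ext U_\C=U_\C\otimes(H_\C/U_\C),$$
which is the pencil of tensors $\sum_j(s+t\theta_j)\,x_j\otimes y_j$. View these tensors as linear maps $(H_\C/U_\C)^*\to U_\C$. Up to scale exactly four nonzero members are singular, and their images are the four coordinate hyperplanes of $U_\C$. So the group permutes these hyperplanes, and hence also the lines $\C x_j$.

Thus $\Sigma=\{\C x_1,\dots,\C x_4\}$ is a rigid configuration. Since $x_j\wedge x_{j^*}\in K_\C$, every $\eps\in\cE(\Sigma)$ satisfies $\eps(j^*)=-\eps(j)$. By Lemma \ref{quarticlem} no nonzero such $\eps$ satisfies \eqref{signeqn}. Theorem \ref{obsthm}(2) completes the proof.
\end{proof}

\begin{remark}
The forms $e_3,e_4$ correspond to the two bundles used in \cite{Voi06}. By themselves they give a quasi-projective group, since the rational complex structure $(u,v)\mapsto(-v,u)$ preserves them. The forms $e_1,e_2$ single out the subspace $U$ and force it to have weight one.
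\end{remark}

\subsection{A Dihedral Quotient and the Proof of Theorem \ref{seventhm}}
We keep $\Lambda$, $U$, $x_j$ and $y_j$ from Section \ref{foursect}, but now give $T$ the complex structure in which $x_1,x_4,y_1,y_4$ have type $(1,0)$. Then $T$ is the square of a two dimensional torus. The dihedral group $G$ of the eight signed permutations of $(u,v)$ acts on it holomorphically. The integral forms
$$a=\sum_j\theta_j\,(x_j\wedge x_{j^*}+y_j\wedge y_{j^*}),\qquad b=\sum_jx_j\wedge y_{j^*}$$
have rank $8$ and type $(1,1)$. For $g\in G$ they satisfy $g^*a=a$ and $g^*b=\det(g)\,b$, where $g$ is regarded as a $2\times2$ matrix. The kernel $G^+$ of $\det$ is generated by $r(u,v)=(-v,u)$.

Let $C$ be a connected unramified $G$-cover of a curve of genus two, and let $\omega$ generate $H^2(C,\Z)$. The diagonal action of $G$ on $T\times C$ is free. So $B=(T\times C)/G^+$ is a compact K\"ahler manifold with a free holomorphic involution $\iota$. The class $a+\omega+b$ is $G^+$-invariant, so a positive multiple of it is the pullback of $c_1(\cL)$ for a holomorphic line bundle $\cL$ on $B$.

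Let $M^+$ be the $(\C^*)^2$-bundle defined by $\cL$ and $\iota^*\cL$. Its points are the triples $(p,z,z')$ with $z\in\cL_p$ and $z'\in\cL_{\iota p}$ nonzero. The involution $(p,z,z')\mapsto(\iota p,z',z)$ extends to a free holomorphic involution of the compactification in Lemma \ref{bundlelem}. The quotient $M$ of $M^+$ is therefore a quasi-K\"ahler manifold of dimension $7$. It is aspherical because $B$ and $(\C^*)^2$ are. Theorem \ref{seventhm} follows from the next two lemmas.

\begin{lemma}
The group $\pi_1(M^+)$ is quasi-projective.
\end{lemma}

\begin{proof}
Replace the complex structure of $T$ by $r$. As $r$ is rational, $T$ becomes an Abelian variety. The group $G^+$ still acts holomorphically, so $B$ becomes projective. The forms $a$ and $b$ are $r$-invariant, hence of type $(1,1)$. The Euler classes of $M^+$ pull back to multiples of $a+\omega\pm b$, so they are of type $(1,1)$ as well. Now apply Lemma \ref{bundlelem}.
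\end{proof}

\begin{lemma}
The group $\pi_1(M)$ is not quasi-projective.
\end{lemma}

\begin{proof}
Let $M_0$ be the pullback of $M^+$ to $T\times C$. It is a $G$-cover of $M$. Put $H=H(\pi_1(M_0))$ and $K=K(\pi_1(M_0))$, and let $P=H^1(T,\C)$ and $Q=H^1(C,\C)$. Let $K_0$ be the kernel of $\ext Q\to H^2(C,\C)$, and choose $w\in\ext Q$ that maps to $\omega$. The Euler classes of $M_0$ are independent and have the same span as $a+\omega$ and $b$. So the Leray spectral sequence gives
$$H_\C=P\oplus Q,\qquad K_\C=K_0\oplus\C(a+w)\oplus\C b.$$

Suppose that $\pi_1(M)$ is the fundamental group of a smooth quasi-projective variety, and let $Y$ be the $G$-cover of this variety that corresponds to $M_0$. The action of $G$ on $H$ is induced by conjugation in $\pi_1(M)$, so it is the same for $Y$ as for $M_0$. By Theorem \ref{delignethm} we get an action of $\bS$ on $H_\C$ that preserves $K_\C$ and commutes with $G$. From now on Hodge types refer to $Y$.

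{\it Step 1: $\bS$ preserves $P$ and $Q$.} A nonzero combination of $a$ and $b$ is the sum of a nonzero form in the variables with indices $1,2$ and a nonzero form in those with indices $3,4$. It thus has rank at least four. Hence the elements of rank two in $K_\C$ lie in $K_0$. Their supports span $Q$, since $C$ has genus at least two. So $\bS$ preserves $Q$ and $K_0=K_\C\cap\ext Q$.

The group $G$ acts on the classes of $a+w$ and $b$ in $K_\C/K_0$ by different characters. Therefore $\bS$ preserves both $K_0\oplus\C(a+w)$ and $K_0\oplus\C b$. In $(K_0\oplus\C b)\setminus K_0$ the elements of least rank are the nonzero multiples of $b$. So $\bS$ preserves $\C b$ and its support $P$. It now follows that $\bS$ acts by one and the same character on $a$ and on the class of $w$ in $\ext Q/K_0$. As $a$ is real, this common type is $(1,1)$ or $(2,2)$.

{\it Step 2: the type is $(1,1)$.} The pairing $Q\times Q\to\ext Q/K_0$ is nondegenerate and $\bS$-equivariant. If its values had type $(2,2)$, all of $Q$ would have type $(1,1)$, and would be represented by logarithmic $1$-forms on $Y$. Choose $q_1,q_2\in Q$ that pair nontrivially, and $q_3\neq0$ orthogonal to both. By Theorem \ref{delignethm}(2) the corresponding forms satisfy $\xi_1\wedge\xi_3=\xi_2\wedge\xi_3=0$. Then $\xi_1\wedge\xi_2=0$ on the dense open set where $\xi_3\neq0$. This gives $q_1\wedge q_2\in K_\C\cap\ext Q=K_0$, contrary to our choice.

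{\it Step 3: the contradiction.} Since $a$ has type $(1,1)$, its support $P$ lies in $H^{1,0}\oplus H^{0,1}$. So $H^1(T,\Q)$ is a Hodge structure of weight one with a rational polarization, and the real eigenvector $b$ also has type $(1,1)$. The subspace $U$ is an eigenspace of an element of $G$, so it is a Hodge substructure. Another element of $G$ sends $x_j$ to $y_j$, so this map respects types. Therefore the types of $b$ and $a$ show that the tensors
$$\sum_jx_j\otimes x_{j^*},\qquad\sum_j\theta_j\,x_j\otimes x_{j^*}$$
in $U_\C\otimes U_\C$ are both of type $(1,1)$. View them as isomorphisms $U_\C^*\to U_\C$. The second composed with the inverse of the first is the map $x_j\mapsto\theta_jx_j$, which consequently commutes with $\bS$. Its eigenvalues are distinct, so each $x_j$ is of pure type. The first tensor then shows that $x_j$ and $x_{j^*}$ have opposite types.

Put $\eps(j)=1$ if $x_j$ has type $(1,0)$, and $\eps(j)=-1$ otherwise. Then $\eps(j^*)=-\eps(j)$, and $\eps$ satisfies \eqref{signeqn} by Lemma \ref{pollem}. This contradicts Lemma \ref{quarticlem}.
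\end{proof}

\end{document}
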